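\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title[Orbit closures and escaping trajectories]{Orbit closures, invariant measures and escaping trajectories for the wind-tree model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the periodic wind-tree billiard for all obstacle sizes and almost every direction. We show that Tumarkin's continuous first integral classifies all ergodic invariant Radon measures and all orbit closures up to bounded multiplicity, and that its typical level set is minimal and uniquely ergodic. We then determine the size of trajectories. There is an exponent $2/3<\kappa<1$ such that every trajectory avoiding the corners hits $T^{\kappa+o(1)}$ distinct obstacles by time $T$. Although the billiard is recurrent, the trajectories that escape to infinity fill a set of Hausdorff dimension exactly $1+\kappa$. A second exponent $\delta$ gives both the dimension $1+\delta$ of a typical orbit closure and the time $T^{\delta+o(1)}$ that a typical trajectory spends near its starting point.
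\end{abstract}

\maketitle

\section{Introduction}

In the periodic wind-tree model, a particle moves in the plane at unit speed and is reflected by identical $a\times b$ rectangles, $0<a,b<1$, centred at the points of $\Z^2$. The model goes back to P.~and T.~Ehrenfest \cite{EE}, and its periodic version to Hardy and Weber \cite{HW}. Unfolding turns the billiard in direction $\theta$ into a straight-line flow on an infinite translation surface $X_\infty$, which is a $\Z^2$-cover of a compact one.

Teichm\"uller dynamics has produced three basic theorems, each valid for all $a,b$ and almost every $\theta$. Trajectories diffuse with exponent $2/3$ (Delecroix, Hubert and Leli\`evre \cite{DHL}). Almost all of them are recurrent (Avila and Hubert \cite{AH}). The flow is not ergodic and has no dense orbit (Fr\k{a}czek and Ulcigrai \cite{FU}).

The last theorem leaves open what the orbit closures and the ergodic measures actually are. Tumarkin \cite{T2} raised these questions and constructed a continuous invariant function $\hat h$ from $X_\infty$ to a two-dimensional torus. He used it to prove that orbit closures have Hausdorff dimension less than $2$ in directions which are periodic for the Teichm\"uller flow and satisfy a hyperbolicity assumption. Such directions form a countable set. Here we describe the dynamics in almost every direction.

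We call the non-empty fibres of $\hat h$ \emph{levels}. A trajectory is \emph{regular} if it never hits a corner, in the future or in the past. A level is \emph{regular} if it contains no corner, and all but countably many levels are regular. A regular trajectory \emph{escapes} if it tends to infinity as $t\to+\infty$. Invariant measures are always assumed to be carried by regular trajectories.

Every ergodic measure and every orbit closure lies in a single level. Our first theorem says that the level determines it up to bounded ambiguity.

\begin{thm}\label{thm:A}
For all $a,b\in(0,1)$ there is an integer $K$ such that, for almost every $\theta$, every level $\cL$ has the following properties.
\begin{enumerate}
\item Up to scaling, $\cL$ carries at most $K$ ergodic invariant Radon measures.
\item The regular trajectories in $\cL$ have at most $K$ distinct closures.
\item At most $K$ trajectories in $\cL$ escape.
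\end{enumerate}
Every regular level carries at least one ergodic invariant Radon measure and contains at least one escaping trajectory.
\end{thm}

On typical levels there is no ambiguity. We call a regular level \emph{minimal} if each of its two-sided trajectories is dense in it.

\begin{thm}\label{thm:B}
For all $a,b\in(0,1)$ and almost every $\theta$, the following hold.
\begin{enumerate}
\item Outside a set of Hausdorff dimension less than $2$, every $p\in X_\infty$ lies on a minimal level. In particular, the orbit closure of $p$ equals $\hat h^{-1}(\hat h(p))$.
\item For almost every $p$, the level of $p$ carries a unique invariant Radon measure up to scaling.
\end{enumerate}
\end{thm}

Our third theorem gives the exact size of these sets, and links it to quantities which can be read off a single billiard trajectory.

\begin{thm}\label{thm:C}
For all $a,b\in(0,1)$ there are constants $\kappa$ and $\delta$, with
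\[ 2/3<\kappa<1,\qquad 1-\kappa\le\delta<1, \]
such that the following hold for almost every $\theta$.
\begin{enumerate}
\item Every regular trajectory hits $T^{\kappa+o(1)}$ distinct obstacles during the time interval $[0,T]$. Over all time, it hits $r^{3\kappa/2+o(1)}$ of the obstacles within distance $r$ of its starting point.
\item The union of the escaping trajectories has Hausdorff dimension exactly $1+\kappa$. The image of $\hat h$ has Hausdorff dimension $3\kappa/2$.
\item For almost every $p$, the orbit closure of $p$ has Hausdorff dimension exactly $1+\delta$. Up to time $T$, the trajectory of $p$ spends time $T^{\delta+o(1)}$ in any given bounded neighbourhood of $p$.
\end{enumerate}
The pair $(\kappa,\delta)$ is the same for all $(a,b)$ outside a countable set.
\end{thm}

Thus the trace of a trajectory is, at large scales, a fractal of dimension strictly between $1$ and $3/2$. Moreover, in a typical recurrent direction the escaping trajectories fill a set of dimension greater than $5/3$. Delecroix \cite{D} constructed divergent trajectories in exceptional directions. For the analogous dimension problem for cylinder maps over rotations, see \cite{FrL}.

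\begin{rem}
There is a homomorphism $\beta$ from $\Z^2$ to the torus with $\hat h(k\cdot p)=\hat h(p)+\beta(k)$. Let $O\subset X_\infty$ be the unfolded boundary of the obstacle at the origin. By Theorem~\ref{thm:B}, a typical trajectory through $p$ hits the obstacle at $k$ if and only if $\hat h(p)-\beta(k)\in\hat h(O)$. The obstacles it hits therefore form a cut-and-project set with a fractal window. Theorem~\ref{thm:B} also shows that the ergodic components of area are the unique measures on typical levels.

This picture is very different from that for self-similar covers, where the ergodic Radon measures are the Maharam measures (see \cite{ANSS,Ho,T1}, and \cite{ACRT} for recent work).
\end{rem}

\begin{rem}
We obtain $\kappa$ and $\delta$ as subadditive limits and do not compute them. We do not know whether they change on the countable set of Veech tables, or whether some exceptional levels carry several ergodic measures.
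\end{rem}

The proofs take place on a $\Z^4$-cover, where $\hat h$ lifts to a function with values in $\R^2$. The value of this function and the position in the table give complementary coordinates on the deck group. Counting lattice points then shows that, at most scales, only boundedly many Rokhlin towers meet a given compact piece of a level.

This is an analogue for the Kontsevich--Zorich cocycle of Garsia's separation lemma for Pisot numbers \cite{G}. Our use of it is inspired by work on self-similar measures with overlaps \cite{L,FL}, and the bound on the number of measures follows the usual argument for systems of finite rank \cite{BKMS}. The invariant function is a relative of Bufetov's cocycles \cite{Bu} and of the Franks semiconjugacy (see \cite{Bo}). To join up the towers in a level, we use a pseudo-Anosov map acting trivially on the deck group. Such maps appear in \cite{HoW,P,CHLP}.

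Section~\ref{sec:back} recalls the background, and Section~\ref{sec:towers} sets up the towers. Section~\ref{sec:H} constructs the invariant function and proves the separation lemma. Section~\ref{sec:levels} treats orbit closures and measures. Section~\ref{sec:dim} computes the dimensions and deduces the three theorems.

\section{Background on translation surfaces}\label{sec:back}

\subsection{The wind-tree surfaces}
We recall some facts from \cite{DHL}. The surface $X_\infty$ is a $\Z^2$-cover of a genus five surface $X$. In turn, $X$ is an unramified $(\Z/2\Z)^2$-cover of a surface $Y\in\mathcal H(2)$. The Klein group splits $H_1(X,\R)$ into four rational symplectic subspaces, orthogonal for the intersection form $\langle\cdot,\cdot\rangle$. Two of them, $V_1=E^{-+}$ and $V_2=E^{+-}$, are planes containing integer classes $\gamma_1$ and $\gamma_2$ which define the cover $X_\infty$.

Put $V=V_1\oplus V_2$. Let $\Gamma\cong\Z^4$ be the projection of $H_1(X,\Z)$ to $V$, and let $\hat X$ be the corresponding connected $\Gamma$-cover of $X$. Write
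\[ \chi(u)=(\langle\gamma_1,u\rangle,\langle\gamma_2,u\rangle). \]
Then $X_\infty=\hat X/(\Gamma\cap\ker\chi)$. With suitable signs, $u\in\Gamma$ translates the table by $\chi(u)$.

\subsection{Generic directions}
Normalise areas to $1$. Consider Klein covers of surfaces in the $SL(2,\R)$-orbit closure of $Y$, with a labelled deck group and a marked outgoing horizontal separatrix. Let $\cN$ be the connected component of this space containing $X$. It is a finite cover of the orbit closure, and $V_1,V_2,\Gamma$ are local systems over it. The Teichm\"uller flow $g_t=\mathrm{diag}(e^t,e^{-t})$ is ergodic for the natural affine probability measure $\nu$ on $\cN$.

By McMullen's classification \cite{Mc}, either $Y$ is a Veech surface or its orbit is dense in $\mathcal H(2)$. The first case occurs for countably many $(a,b)$, including all rational pairs (see \cite[Section 2]{DHL}). In the second case $\cN$ does not depend on $(a,b)$.

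\begin{thm}[\cite{CE,DHL}]\label{thm:CE}
Let $\omega$ be $X$ rotated so that the direction $\theta$ is vertical. For almost every $\theta$, the forward orbit $(g_t\omega)$ equidistributes with respect to $\nu$. Moreover, each $V_i$ contains a vector $\alpha_i\neq0$ whose Hodge norm at $g_t\omega$ is $e^{-2t/3+o(t)}$, while every vector in $V_i\setminus\R\alpha_i$ has norm $e^{2t/3+o(t)}$. The same holds for $\nu$-almost every $\omega\in\cN$.
\end{thm}

In \cite{CE}, equidistribution is stated for strata. It passes to the finite cover $\cN$, because any limit of the empirical measures there is invariant and absolutely continuous with respect to the ergodic measure $\nu$.

\subsection{A periodic orbit with trivial monodromy}
For Veech surfaces the next lemma is known \cite{HoW,P}. We include a short proof.

\begin{lemma}\label{lem:pA}
Some periodic orbit of $g_t$ in $\cN$ has trivial monodromy on $V$.
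\end{lemma}

\begin{proof}
We may assume that $X$ is a Veech surface, since otherwise $\cN$ contains the manifold associated with $a=b=1/2$. Let $\Pi$ be a free subgroup of finite index in the affine group of $X$ which commutes with the Klein group. The derivative embeds $\Pi$ as a lattice in $SL(2,\R)$. Its action on $V_i$ is a homomorphism $\rho_i:\Pi\to SL(2,\Z)$.

By Theorem~\ref{thm:CE}, there are arbitrarily large $t$ for which a set of directions of definite measure has two properties: the orbit at time $t$ lies in a fixed compact set, and the cocycle on $V_i$ has norm at most $e^{0.7t}$. Each such direction gives an element $f\in\Pi$ with $\|\rho_i(f)\|=O(e^{0.7t})$. A given $f$ arises from a set of directions of measure $O(e^{-2t})$, so we obtain at least a constant times $e^{2t}$ elements. But $SL(2,\Z)$ has only $O(e^{1.4t})$ matrices of this size. Hence $\ker\rho_i$ is non-trivial.

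Two non-trivial normal subgroups of a free group intersect non-trivially, and a non-trivial normal subgroup of a lattice contains a hyperbolic element. A power of a hyperbolic element of $\ker\rho_1\cap\ker\rho_2$ gives the required orbit.
\end{proof}

\section{Covers and towers}\label{sec:towers}

\subsection{A section for the Teichm\"uller flow}
Let $\omega_*$ lie on the orbit given by Lemma~\ref{lem:pA}. It has no vertical or horizontal saddle connection. Choose an initial segment $I$ of the marked separatrix over which $\omega_*$ decomposes into zippered rectangles \cite{V,Y}, indexed by a finite set $\cA$. Moving $\omega_*$ along its orbit, we assume that $|I|=1$.

Nearby surfaces have decompositions with the same combinatorics. They are described by the real and imaginary parts $(\lambda,\tau)$ of the periods. The vector $\lambda$ determines the first return map of the vertical flow to $I$. The vector $\tau$ determines the heights of the rectangles and the gluing of their vertical sides. Apart from the area condition, $\cN$ is given locally by linear equations on $\lambda$ and on $\tau$ separately.

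Let $\cS$ be a small neighbourhood of $\omega_*$ in the hypersurface $\{|I|=1\}$ of $\cN$. We take it to be the product of a ball of vectors $\lambda$ and a ball of projective classes $[\tau]$. The measure $\nu$ induces a probability measure $\PP$ on $\cS$, equivalent to the product of the Lebesgue measures and ergodic for the first return map $G$.

For $\omega\in\cS$, write $0=t_0<t_1<\cdots$ for the return times, and set
\[ \omega_n=g_{t_n}\omega,\qquad r_n=t_{n+1}-t_n,\qquad \bar t=\int t_1\,d\PP . \]
The $r_n$ are bounded away from $0$. The letter $C$ denotes constants depending only on $\cS$.

The map $G$ lifts to a map $\hat G$ on pairs $(\omega,p)$, where $p$ is a point of the surface $\omega$. This map preserves $\PP\times\text{area}$ and is ergodic. Indeed, forward Birkhoff averages of continuous functions are constant along vertical leaves, and the vertical flow is ergodic for almost every $\omega$ \cite{Ma}. So these averages depend only on $\omega$, and hence are constant.

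\subsection{Towers}
Let $\omega\in\cS$ have no vertical saddle connection and return to $\cS$ infinitely often. Identify $I$ with one of its lifts to $\hat X$, and put $\hat I=\Gamma I$. The rectangles of $\omega_n$, viewed in $\omega$, stand on the initial segment $I^{(n)}\subset I$ of length $e^{-t_n}$.

We call their lifts to $\hat X$ the \emph{$n$-towers}. They are indexed by pairs $(j,v)\in\cA\times\Gamma$, where $j$ is the \emph{type} and the base lies in $vI^{(n)}$. With a half-open convention they partition $\hat X$. We write
\[ c_n(p)=(j_n(p),v_n(p)) \]
for the $n$-tower containing $p$.

For $m\le n$, an $n$-tower $c'$ is a stack of full-height vertical strips of $m$-towers. Let $[c:c']$ be the number of these strips lying in the $m$-tower $c$. If it is positive, we say that $c'$ \emph{crosses} $c$. The horizontal cross-sections of $n$-towers which lie in $\hat I$ are the \emph{$n$-floors}. They form nested partitions of $\hat I$, and their endpoints lie on singular vertical leaves. We write $\#c$ for the number of floors of $c$ contained in $I$.

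Trivialise $V$ over $\cS$, and fix a Euclidean norm $|\cdot|$ making $V_1$ and $V_2$ orthogonal. Let $M_n$ be the monodromy from $\omega$ to $\omega_n$, and let $M_{i,n}$ be its restriction to $V_i$. Put $|u|_n=|M_nu|$. This norm is comparable to the Hodge norm at $\omega_n$. Since $M_{i,n}$ has determinant one, $\|M_{i,n}^{-1}\|=\|M_{i,n}\|$.

If $\cS$ is small enough, the following properties hold.
\begin{enumerate}
\item[(P1)] The width and height of an $n$-tower are within a factor $C$ of $e^{-t_n}$ and $e^{t_n}$. Thus $\sum_{c'}[c:c']\le Ce^{t_n-t_m}$ for every $m$-tower $c$, the sum being over $n$-towers.
\item[(P2)] There is $l_0$ such that every $(n+l_0)$-tower crosses $n$-towers of all types.
\item[(P3)] For each $j$ there is a finite generating set $U_j\subset\Gamma$, independent of $\omega$, such that for each $u\in U_j$ a vertical segment joins the $0$-towers $(j,0)$ and $(j,u)$.
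\item[(P4)] The norms $|\cdot|_n$ and $|\cdot|_{n+1}$ are within a factor $Ce^{r_n}$ of each other, and $|\langle u,u'\rangle|\le C|u|_n|u'|_n$. A $|\cdot|_n$-ball of radius $R\ge1$ contains at most $CR^4$ points of $\Gamma$.
\item[(P5)] If $p,p'\in\hat X$ are at distance $\ell$ in the metric of $\omega_n$, then $|v_n(p)-v_n(p')|_n\le C(1+\ell)$. Also $|v_{n+1}(p)-v_n(p)|_n\le Ce^{r_n}$.
\end{enumerate}

Properties (P2) and (P3) come from the minimality of the vertical flow on $\omega_*$. Long vertical segments cross every rectangle, and the first return loops to any horizontal interval generate $H_1(X,\Z)$. Both facts persist near $\omega_*$. The other properties follow from the relative compactness of $\cS$ and the standard bound on the growth of the Hodge norm. For the last inequality, note that $p$ is at bounded $\omega_{n+1}$-distance, and so at $\omega_n$-distance at most $Ce^{r_n}$, from the left endpoint of $v_{n+1}(p)I$.

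The matrices $M_n$ and the crossing numbers between $m$-towers and $n$-towers, for $m\le n\le L$, form the \emph{pattern of length $L$} of $\omega$. The pattern is determined by a finite Rauzy--Veech path. It is therefore locally constant, and $t_L$ is continuous, on an open subset of $\cS$ of full measure.

\begin{defn}
A surface $\omega\in\cS$ is \emph{generic} if it has no vertical saddle connection and satisfies the conclusions of Theorem~\ref{thm:CE}.
\end{defn}

Almost every $\omega\in\cS$ is generic. For generic $\omega$, the sequence $(\omega_n)$ equidistributes with respect to $\PP$ and $t_n/n\to\bar t$. In particular $r_n=o(n)$. By truncation, we obtain
\begin{equation}\label{eq:equi}
\frac1n\sum_{k<n}f(\omega_k)\to\int f\,d\PP
\end{equation}
for every almost everywhere continuous $f$ bounded in absolute value by a multiple of some $t_L$. This applies to the indicator of any condition on the pattern of length $L$.

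\subsection{Towers near the periodic orbit}

\begin{lemma}\label{lem:pattern}
Let $F\subset\cA\times\Gamma$ be finite. There are arbitrarily large $k$ such that, for all $\omega$ in a neighbourhood of $\omega_*$ depending on $k$, the monodromy $M_k$ is trivial and every $0$-tower is crossed
\begin{enumerate}
\item by all the $k$-towers in some $\Gamma$-translate of $F$;
\item by at most $Ck^4$ $k$-towers altogether.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $\omega_*$. Let $k_0$ be a $G$-period with trivial monodromy. Take it so large that every $k_0$-tower crosses $0$-towers of all types, and contains a segment as in (P3), up to translation, for each $j$ and each $u\in U_j$.

Let $S_l(j,j')$ be the set of $v$ such that the $lk_0$-tower $(j',v)$ crosses the $0$-tower $(j,0)$. Since the monodromy is trivial,
\[ S_{l+l'}(j,j'')=\bigcup_{j'}\big(S_l(j,j')+S_{l'}(j',j'')\big). \]
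Thus $S_l(j,j')$ lies in a ball of radius $Cl$, which gives (2).

The difference set $S_1(j,j)-S_1(j,j)$ contains the generating set $U_j$. Hence, for large $l$, the $l$-fold sumset of $S_1(j,j)$ contains a translate of any prescribed finite subset of $\Gamma$. Choose $s_{j'}\in S_1(j,j')$ for each $j'$. Applying this to $\{v-s_{j'}:(j',v)\in F\}$ gives (1), with $k=(l+1)k_0$.
\end{proof}

\section{The invariant function}\label{sec:H}

Fix a generic $\omega$, and non-zero integer classes $\gamma_i\in V_i$. For the wind-tree we use the classes defining $X_\infty$, and for other surfaces any fixed choice will do.

\subsection{Construction}
Non-zero vectors of $\Gamma$ have norms $|\cdot|_n$ bounded below. So $\gamma_i\notin\R\alpha_i$, and we may normalise $\langle\alpha_i,\gamma_i\rangle=1$. Put $\psi(u)=(\langle\alpha_1,u\rangle,\langle\alpha_2,u\rangle)$. Then
\begin{equation}\label{eq:basis}
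u=\sum_{i=1,2}\big(\psi_i(u)\gamma_i-\chi_i(u)\alpha_i\big)\qquad(u\in V).
\end{equation}
Define
\[ A_{i,n}=\sum_{k\ge n}e^{r_k}|\alpha_i|_k,\qquad B_{i,n}=\sum_{k<n}e^{r_k}|\gamma_i|_k . \]
By genericity, $A_{i,n}=e^{-2t_n/3+o(n)}$ and $B_{i,n}=e^{2t_n/3+o(n)}$.

The next proposition recovers the function of \cite{T2}, together with the estimates we need.

\begin{prop}\label{prop:H}
The limit $H(p)=\lim_n\psi(v_n(p))$ exists for all $p\in\hat X$, and
\begin{equation}\label{eq:tails}
|H_i(p)-\psi_i(v_n(p))|\le CA_{i,n},\qquad |\chi_i(v_n(p)-v_0(p))|\le CB_{i,n}.
\end{equation}
The function $H:\hat X\to\R^2$ is locally H\"older of every exponent less than $2/3$. It is constant on vertical segments and satisfies $H(up)=H(p)+\psi(u)$ for $u\in\Gamma$. For every $n$-tower $c$, the set $H_i(c)$ is an interval with
\begin{equation}\label{eq:width}
C^{-1}|\alpha_i|_n\le|H_i(c)|\le CA_{i,n}.
\end{equation}
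\end{prop}

\begin{proof}
Convergence and \eqref{eq:tails} follow by summing the increments $v_{k+1}-v_k$, using (P4) and (P5). Equivariance is clear.

By (P5) and \eqref{eq:tails}, two points at $\omega_n$-distance at most $1$ have values of $H_i$ differing by at most $CA_{i,n}$. This applies to points at $\omega$-distance at most $e^{-t_n}$, which gives H\"older continuity because $t_{n+1}/t_n\to1$. For large $n$, it also applies to any two points of a vertical segment.

The upper bound in \eqref{eq:width} follows from \eqref{eq:tails}. For the lower bound, apply (P3) to $\omega_n$. If $c$ has type $j$, then $H_i(c)$ meets $H_i(c)+\psi_i(u)$ for each $u\in M_n^{-1}U_j$. Since $U_j$ spans $V$, one of these $u$ has $|\psi_i(u)|\ge C^{-1}|\alpha_i|_n$.
\end{proof}

By \eqref{eq:basis}, $\Lambda=\psi(\Gamma\cap\ker\chi)$ is a lattice in $\R^2$. The function $H$ descends to
\[ \hat h:X_\infty\to\R^2/\Lambda . \]
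The preimage in $\hat X$ of a level of $\hat h$ is a union of fibres of $H$. These are relatively open and closed, and are permuted simply transitively by $\Gamma\cap\ker\chi$. So \emph{each fibre of $H$ projects homeomorphically onto a level of $\hat h$}, conjugating the flows.

From now on we work in $\hat X$, and call the non-empty fibres of $H$ levels. We write $\cL(p)$ for the level of $p$. If a level meets a tower, then it meets each of its floors. A regular level contains no endpoint of a floor.

\subsection{Separation}
A \emph{window} is a finite union of translates of $I$ which contains $I$. With a sufficiently large constant $C_0$, put
\[ D_n=C_0\max_i\big(A_{i,n}|\gamma_i|_n+B_{i,n}|\alpha_i|_n\big). \]
Then $D_n\ge1$ and $\log D_n=o(n)$.

\begin{lemma}\label{lem:sep}
For all $p,p'\in\hat X$,
\[ |v_n(p)-v_n(p')|_n\le\tfrac12D_n+\sum_i\Big(|H_i(p)-H_i(p')|\,|\gamma_i|_n+|\chi_i(v_0(p)-v_0(p'))|\,|\alpha_i|_n\Big). \]
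In particular, let $Q$ be a window and let $n$ be large in terms of $Q$. Then $|v_n(p)-v_n(p')|_n\le D_n$ whenever $p,p'\in Q$ lie on the same level. For $Q=I$ this holds for all $n$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:basis} to $u=v_n(p)-v_n(p')$ and use \eqref{eq:tails}. For the second assertion, note that $|\alpha_i|_n\to0$.
\end{proof}

Put $\sigma=2\bar t/3$. We say that $n$ is \emph{$R$-good} if $D_n\le R$ and, for $i=1,2$ and all $s\ge0$,
\[ A_{i,n+s}\le Re^{-\sigma s/2}|\alpha_i|_n,\qquad r_{n+s}\le R(1+s). \]
By Lemma~\ref{lem:sep} and (P4), there is a constant $K_R\ge|\cA|$ with the following property. At a large $R$-good time $n$, \emph{at most $K_R$ $n$-towers meet $\cL\cap Q$}, for every level $\cL$. Here ``large'' depends only on the window $Q$, and can be omitted when $Q=I$.

\begin{lemma}\label{lem:good}
For every $\eps>0$ there is $R$, independent of the generic surface $\omega$, such that the $R$-good times have lower density at least $1-\eps$.
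\end{lemma}

\begin{proof}
We treat each $i$ separately and drop it from the notation. Fix a small $\eta>0$. By the subadditive ergodic theorem, there is $L$ with $\int|L^{-1}\log\|M_L\|-\sigma|\,d\PP<\eta$. Put
\[ x_k=\frac1L\log\frac{|\alpha|_k}{|\alpha|_{k+L}},\qquad y_k=\frac1L\log\frac{|\gamma|_{k+L}}{|\gamma|_k}. \]
Both are at most $L^{-1}\log\|M_L(\omega_k)\|$, and both have Ces\`aro limit $\sigma$. By \eqref{eq:equi}, the sequences $|x_k-\sigma|$ and $|y_k-\sigma|$ therefore have upper mean at most $2\eta$.

Put $s_k=C(t_{k+L}-t_k)$. Here $C$ is so large that $s_k\ge r_k$ and the norms at times $k,\dots,k+L$ are within a factor $e^{s_k}$ of one another. Choose $S$ with $\int(s_0-S)^+\,d\PP<\eta$. Then
\[ f_k=|x_k-\sigma|+|y_k-\sigma|+(s_k-S)^+ \]
has upper mean at most $5\eta$. By the Hardy--Littlewood maximal inequality, all $n$ outside a set of upper density $O(\eta)$ have the following property: $f$ has average at most $\sigma/10$ on every interval of integers containing $n$.

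Fix such an $n$. For every $m$ we have $s_m\le S+\sigma(|m-n|+1)/10$. The sums of $x_k$ and of $y_k$ between $n$ and $m$ telescope, up to an error $s_n+s_m$. Hence
\[ \Big|\log\frac{|\alpha|_m}{|\alpha|_n}+\sigma(m-n)\Big|\le S'+\frac\sigma5|m-n|,\qquad
\Big|\log\frac{|\gamma|_m}{|\gamma|_n}-\sigma(m-n)\Big|\le S'+\frac\sigma5|m-n|, \]
where $S'$ depends only on $S$ and $\sigma$. Summing geometric series gives the required bounds on $A_{n+s}$ and $r_{n+s}$. It also bounds $B_n/|\gamma|_n$.

It remains to bound $|\alpha|_n|\gamma|_n$. There is a bounded $s$ with $|\alpha|_{n+s}\le|\alpha|_n/2$ and $|\gamma|_{n+s}\ge2|\gamma|_n$, and the monodromy from time $n$ to time $n+s$ has bounded norm. So the angle between the lines $\R\alpha$ and $\R\gamma$ at time $n$ is bounded below. Since $\langle\alpha,\gamma\rangle=1$, the product $|\alpha|_n|\gamma|_n$ is bounded.
\end{proof}

\subsection{Blocks and porosity}
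Let $L\ge1$, and let $\cB$ be a set of times of lower density $d>0$. Take the least $m\in\cB$, then the least element of $\cB$ which is at least $m+L$, and so on. The resulting intervals $[m,m+L]$ are the \emph{blocks} of $\cB$, and their endpoints are the \emph{cuts}. The number $q=q(n)$ of blocks contained in $[0,n]$ satisfies
\[ (d-o(1))\,n/L\le q\le n/L . \]
The rest of $[0,n]$ consists of at most $q+1$ intervals, which we call \emph{gaps}.

\begin{lemma}\label{lem:porous}
Suppose that $\cB$ consists of $R$-good times, and let $Z\subset I$. Assume that, for every large $m$ at which a block starts, each $m$-floor in $I$ contains an $(m+L)$-floor disjoint from $Z$. Then $Z$ meets $O(e^{(1-\eta)t_n})$ $n$-floors, where $\eta>0$ depends only on $R,L,d$. In particular $\dim_HZ\le1-\eta$.
\end{lemma}

\begin{proof}
At an $R$-good time $m$ we have $t_{m+L}-t_m\le RL^2$. By (P1), every $(m+L)$-floor occupies a definite proportion of the $m$-floor containing it. So the total length of the floors meeting $Z$ drops by a definite factor across each block.
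\end{proof}

\begin{cor}\label{cor:thin}
There is $\eta>0$ such that every level meets $O(e^{(1-\eta)t_n})$ $n$-floors in $I$. In particular, the union of the non-regular levels meets $I$ in a set of dimension at most $1-\eta$.
\end{cor}

\begin{proof}
Choose $R$ such that the $R$-good times have positive lower density, and let $m$ be $R$-good. By \eqref{eq:width}, the $H_1$-image of an $m$-floor has length at least $C^{-1}|\alpha_1|_m$. The images of its $(m+L)$-subfloors have length at most $CRe^{-\sigma L/2}|\alpha_1|_m$. If $L$ is large in terms of $R$, these images cannot all contain the same value. Now apply Lemma~\ref{lem:porous}.
\end{proof}

\section{Orbit closures and invariant measures}\label{sec:levels}

We identify an invariant Radon measure with its transverse measure $\mu$ on $\hat I$. All floors of a tower $c$ then have the same mass, which we denote by $\mu(c)$.

\subsection{Every level}

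\begin{thm}\label{thm:every}
There is $K$ such that, for every generic $\omega$, the levels of $H$ satisfy the conclusions of Theorem~\ref{thm:A}.
\end{thm}

\begin{proof}
Choose $R$ as in Lemma~\ref{lem:good} for $\eps=1/2$, and put $K=K_R$. For every window $Q$, there are infinitely many $n$ such that at most $K$ $n$-towers meet $\cL\cap Q$.

\emph{Measures.} Non-proportional ergodic measures are mutually singular, and hence linearly independent. If $\cL$ carried $K+1$ of them, they would remain independent when evaluated on finitely many floors $P_1,\dots,P_s$. Choose a window $Q$ containing these floors, and a large $n$ as above. For every invariant measure $\mu$ on $\cL$,
\[ \mu(P_k)=\sum_c\mu(c)\cdot(\text{number of floors of $c$ in $P_k$}), \]
where $c$ runs over the $n$-towers meeting $\cL\cap Q$. So the vectors $(\mu(P_k))_k$ span a space of dimension at most $K$, a contradiction. The same argument shows that all the invariant Radon measures on $\cL$ span a space of dimension at most $K$.

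\emph{Closures.} Given $K+1$ regular trajectories in $\cL$, choose a point of each in a common window. Two of these points lie in the same $n$-tower for infinitely many $n$. For such $n$, the trajectory of each passes within $Ce^{-t_n}$ of the other point. So the two trajectories have the same closure.

\emph{Escaping trajectories.} Given $K+1$ escaping trajectories in $\cL$, choose a window $Q$ meeting them all, and consider their last visits to $Q$. Two of these last visits lie in the same $n$-tower for infinitely many $n$. Both must lie in the highest floor of that tower contained in $Q$. They are thus within $Ce^{-t_n}$ of each other, and so coincide.

\emph{Existence of an escaping trajectory.} Let $\cL$ be regular. Choose a window $Q$ meeting each of the finitely many orbit closures in $\cL$. Let $E_n$ be the set of points of $\cL\cap Q$ which lie in the highest floor in $Q$ of their $n$-tower. These sets are non-empty, compact and decreasing. Take a point $p$ in their intersection.

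A compact piece of a regular trajectory avoids $\Gamma I^{(n)}$ for large $n$, and so lies in a single $n$-tower. Hence $p$ never returns to $Q$. Its forward limit set is therefore a closed invariant subset of $\cL$ disjoint from $Q$. By the choice of $Q$, this set is empty, so the trajectory of $p$ escapes.

\emph{Existence of a measure.} Let $\cL$ be regular, and choose an orbit closure $\mathcal M\subset\cL$ which is minimal for inclusion. Let $\hat T$ be the first return map to $\hat I$, and let $x\in\mathcal M\cap Q$ for some window $Q$. The set $\mathcal M\cap Q$ is compact and open in $\mathcal M\cap\hat I$. By minimality, finitely many of its $\hat T$-iterates cover any compact subset of $\mathcal M\cap\hat I$.

It follows that the counting measures on $\{\hat T^kx:|k|\le n\}$, normalised to give mass $1$ to $Q$, are locally bounded. Any vague limit is a non-zero invariant Radon measure. The cone of invariant Radon measures on $\cL$ is closed and finite-dimensional, so it has an extreme ray, which is ergodic.
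\end{proof}

\subsection{Synchronisation}
We first work with $\PP$-typical surfaces. We then extract a condition on finite patterns, which \eqref{eq:equi} transfers to every generic surface.

\begin{lemma}\label{lem:accum}
For $\PP$-almost every $\omega$ and almost every $p\in\hat X$, the level $\cL(p)$ is regular and every trajectory in it has $p$ in its closure.
\end{lemma}

\begin{proof}
Let $E_\ell$ be the set of pairs $(\omega,p)$ such that $\cL(p)$ is regular and each of its trajectories meets the horizontal segment of length $\ell$ centred at $p$. This condition is $\Gamma$-invariant. It is coanalytic, hence measurable. If $\hat G^n(\omega,p)\in E_\ell$, then every trajectory in $\cL(p)$ passes within $\ell e^{-t_n}$ of $p$. Since $\hat G$ is ergodic, it suffices to show that some $E_\ell$ has positive measure.

For generic surfaces, the partition of $\hat I$ into levels depends only on $\lambda$. Indeed, $\R\alpha_i$ consists exactly of the classes in $V_i$ whose intersection numbers with vertical segments, closed up along $I$, are bounded. Once $\alpha_1,\alpha_2$ are fixed, continuity, equivariance and invariance determine $H|_{\hat I}$ up to a constant, because the return map to $I$ is minimal.

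By Corollary~\ref{cor:thin}, for almost every pair $(\lambda,x)$ with $x\in I$, the level $\cL(x)$ is regular. By Theorem~\ref{thm:every}, there is then a finite set $F$ of $0$-towers such that every trajectory in $\cL(x)$ passes through one of them. We may assume that $F\supset\cA\times\{0\}$. A single set $F$ works for a set $Z$ of pairs $(\lambda,x)$ of positive measure.

Apply Lemma~\ref{lem:pattern} to $F$ and $\omega_*$. A horizontal segment across a $0$-tower runs from side to side through all the $k$-towers in a translate of $F$. Apply $g_{t_k}$, which returns $\omega_*$ to itself, and then a deck transformation. We obtain a horizontal segment on the cover of $\omega_*$ which runs through all the $0$-towers in $F$.

The sequence of $0$-towers visited by a horizontal segment depends only on $\tau$ and on the height at which it starts. For a segment at a generic height, it is stable under small changes of both. So for all $\tau$ near $\tau_*$ and all $\lambda$, there is a horizontal strip of positive height and bounded length running through every tower in $F$.

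If $(\lambda,x)\in Z$ and $p$ is a point of this strip lying above $x$ in its $0$-tower, then $(\omega,p)\in E_\ell$ for a fixed $\ell$. These pairs have positive measure by Fubini's theorem.
\end{proof}

\begin{defn}
A surface $\omega\in\cS$ is \emph{$(R,L)$-synchronising} if every $0$-tower $c=(j,v)$ is crossed by an $L$-tower $c^\sharp=(j^\sharp,v^\sharp)$ with the following property. Whenever an $L$-tower $(j',v')$ with $|v'-v^\sharp|_L\le R$ crosses a $0$-tower $(j'',v'')$ with $|v''-v|_0\le R$, it also crosses $c$.
\end{defn}

This depends only on the pattern of length $L$.

\begin{lemma}\label{lem:sync}
For each $R$, the probability that $\omega$ is $(R,L)$-synchronising tends to $1$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Let $\omega$ and $p$ be as in Lemma~\ref{lem:accum}, with $p$ in the interior of a $0$-tower $c$. There are finitely many $0$-towers up to translation, so it suffices to show that $c^\sharp=c_L(p)$ works for all large $L$.

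Suppose not. Then for infinitely many $L$ there is a point $p_L$, in a fixed compact set, such that $|v_L(p_L)-v_L(p)|_L\le R$ and $c_L(p_L)$ does not cross $c$. By \eqref{eq:tails},
\[ |H_i(p_L)-H_i(p)|\le C(1+R)A_{i,L}\to0 . \]
So a limit point $p'$ of the $p_L$ lies on the regular level $\cL(p)$. Some compact piece of the trajectory of $p'$ reaches the interior of $c$. For large $L$ with $p_L$ close to $p'$, the parallel piece starting at $p_L$ also reaches $c$, and it avoids $\Gamma I^{(L)}$. Thus $c_L(p_L)$ crosses $c$, a contradiction.
\end{proof}

\subsection{Typical levels}
For an $n$-tower $c=(j,v)$, let $\#^*c$ be the sum of $\#c'$ over the $n$-towers $c'=(j',v')$ with $|v'-v|_n\le D_n$. By Lemma~\ref{lem:sep}, for $x\in I$ the level $\cL(x)$ meets at most $\#^*c_n(x)$ $n$-floors in $I$. By (P1) and (P4), we have $\sum_c\#^*c\le CD_n^4e^{t_n}$. Therefore
\begin{equation}\label{eq:balance}
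\mathrm{Leb}\{x\in I:\#^*c_n(x)>s\,\#c_n(x)\}\le CD_n^4/s\qquad(s>0).
\end{equation}

\begin{thm}\label{thm:typical}
Let $\omega$ be generic. For all $x\in I$ outside a set of dimension less than $1$, the level $\cL(x)$ is regular and minimal. For almost every $x\in I$, it carries a unique invariant Radon measure up to scaling.
\end{thm}

\begin{proof}
Choose $R$ such that the $R$-good times have lower density at least $0.9$. Then choose $L$ such that the $(R,L)$-synchronising surfaces have probability at least $0.9$. The times $m$ for which $m$ and $m+L$ are $R$-good and $\omega_m$ is synchronising have positive lower density. In this proof, $m$ ranges over the starting points of their blocks.

For each $m$-floor $P\subset I$, belonging to a tower $c$, choose an $(m+L)$-floor $P^\sharp\subset P$ of the tower $c^\sharp$. It occupies a definite proportion of $P$. Lemma~\ref{lem:sep} at times $m$ and $m+L$, together with the synchronising property, gives the following.
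\begin{enumerate}
\item[$(*)$] Let $Q$ be a window, let $m$ be large in terms of $Q$, and let $x\in P^\sharp$. Then every $(m+L)$-tower meeting $\cL(x)\cap Q$ crosses $c_m(x)$, and so has a floor in $P$.
\end{enumerate}

\emph{Minimality.} By Lemma~\ref{lem:porous}, the points lying in only finitely many of the floors $P^\sharp$ form a set of dimension at most $1-\eta$.

For a floor $P'\subset\hat I$ of any generation, let $Z(P')$ be the set of $x\in I$ whose level meets $P'$ but whose trajectory does not. Let $m$ be large in terms of $P'$, and let $P\subset I$ be an $m$-floor. We claim that $P$ contains an $(m+L)$-floor disjoint from $Z(P')$. If $P^\sharp$ is disjoint from $Z(P')$, we are done. Otherwise take $x\in P^\sharp\cap Z(P')$ and $y\in\cL(x)\cap P'$. The tower $c_{m+L}(y)$ has a floor in $P'$ and, by $(*)$, a floor in $P$. The latter is disjoint from $Z(P')$, which proves the claim. So $\dim_HZ(P')\le1-\eta$, with $\eta$ independent of $P'$.

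Remove these countably many sets, and also the non-regular levels, using Corollary~\ref{cor:thin}. For any remaining $x$, the trajectory of $x$ meets every floor that $\cL(x)$ meets, so it is dense in $\cL(x)$. By $(*)$, every trajectory in $\cL(x)$ meets arbitrarily small floors containing $x$. Hence $\cL(x)$ is minimal.

\emph{Uniqueness of the measure.} By \eqref{eq:balance} and Fatou's lemma, for almost every $x$ there is $s$ such that
\begin{equation}\label{eq:bal2}
\#^*c_m(x)\le s\,\#c_m(x)
\end{equation}
for infinitely many $m$. This inequality depends only on the $m$-floor $P$ containing $x$. By the conditional Borel--Cantelli lemma, for almost every $x$, infinitely many of these $m$ also satisfy $x\in P^\sharp$. Fix such a point $x$, with $\cL=\cL(x)$ minimal, and consider only these times $m$.

Let $\mu$ be a non-zero invariant Radon measure on $\cL$. By minimality we may normalise $\mu(I)=1$. If $c$ is an $m$-tower meeting $\cL\cap I$, then
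\[ \mu(c)=\sum_{c'}[c:c']\,\mu(c'), \]
and only the $(m+L)$-towers $c'$ meeting $\cL\cap I$ contribute. By $(*)$, each of them crosses $c_m(x)$. Also $[c:c']\le C'$, where $C'=Ce^{RL^2}$. Thus $\mu(c)\le C'\mu(c_m(x))$. With \eqref{eq:bal2}, this gives
\[ 1=\sum_c\#c\cdot\mu(c)\le C's\,\#c_m(x)\,\mu(c_m(x)). \]

Let $\varrho_m$ be the uniform probability measure on the points where the vertical segment through $x$ in $c_m(x)$ meets $I$. We have shown that $\mu\ge\varrho_m/(C's)$ on every $m$-floor in $I$. Let $\varrho$ be a weak limit of the $\varrho_m$ on the compact set $\cL\cap I$. Floors are open and closed in this set, so $\mu\ge\varrho/(C's)$.

The probability measure $\varrho$ does not depend on $\mu$. Hence no two non-zero invariant Radon measures on $\cL$ are mutually singular. By Theorem~\ref{thm:every}, they form a non-trivial finite-dimensional cone, and we have shown that it has only one extreme ray.
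\end{proof}

\section{Hausdorff dimension and growth exponents}\label{sec:dim}

\subsection{The two exponents}
Let $N(m,n)$ and $N^-(m,n)$ be the maximum and the minimum, over all $m$-towers, of the number of $n$-towers crossing it. Then
\[ N(l,n)\le N(l,m)N(m,n),\qquad N(m+l_0,n)\le N^-(m,n)\le N(m,n), \]
where the middle inequality comes from (P2). Similarly,
\[ [c_l(p):c_n(p)]\ge[c_l(p):c_m(p)]\,[c_m(p):c_n(p)]. \]
All these quantities lie between $1$ and the bound in (P1). Kingman's theorem for $G$ and $\hat G$ therefore gives constants $\kappa,\delta\in[0,1]$ such that, in measure,
\begin{equation}\label{eq:king}
\frac{\log N(0,L)}{\bar tL}\to\kappa,\qquad\frac{\log N^-(0,L)}{\bar tL}\to\kappa,\qquad\frac{\log[c_0(p):c_L(p)]}{\bar tL}\to\delta .
\end{equation}
We must show that the same exponents govern every generic surface.

Given a family of blocks, an \emph{itinerary up to time $n$} is a choice of towers at time $0$, at the endpoints of the $q$ blocks in $[0,n]$, and at time $n$. We require that the first has the form $(j,0)$ and that each crosses the previous one. If a level $\cL$ meets the last tower, then every tower of the itinerary meets $\cL\cap I$. Consequently, if all cuts are $R$-good,
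\begin{equation}\label{eq:itin}
\text{each $n$-tower ends at most $K_R^{2q+1}$ itineraries.}
\end{equation}

\begin{prop}\label{prop:exp}
Let $\omega$ be generic.
\begin{enumerate}
\item Both $N(0,n)$ and $N^-(0,n)$ are equal to $e^{\kappa t_n+o(n)}$.
\item $\dim_HH(I)=3\kappa/2$.
\item For almost every $x\in I$, both $\#c_n(x)$ and $\#^*c_n(x)$ are equal to $e^{\delta t_n+o(n)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\eps>0$, and take $R$ from Lemma~\ref{lem:good}. By \eqref{eq:king}, we can choose $L\ge\eps^{-1}(1+\log K_R)$ such that the following hold with probability at least $1-\eps$:
\begin{itemize}
\item $|t_L-\bar tL|<\eps L$;
\item $\log N(0,L)$ and $\log N^-(0,L)$ are within $\eps L$ of $\kappa\bar tL$;
\item in the base of each $0$-tower $c$, all but a proportion $\eps$ of the $L$-floors belong to towers $c'$ with $|\log[c:c']-\delta\bar tL|<\eps L$.
\end{itemize}
Let $\cB$ be the set of $m$ such that $\omega_m$ has these properties and both $m$ and $m+L$ are $R$-good. It has lower density at least $1-3\eps$.

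For large $n$, the blocks in $[0,n]$ then have total Teichm\"uller duration $t_n-O(\eps n)$. So the gaps have total duration $O(\eps n)$, and there are $O(\eps n)$ of them. By (P1), their total contribution to each of the products below lies between $1$ and $e^{O(\eps n)}$. The bound in \eqref{eq:itin} is also $e^{O(\eps n)}$.

(1) Submultiplicativity gives $N(0,n)\le e^{\kappa t_n+O(\eps n)}$. The number of itineraries starting from a given $0$-tower is at least the product of $N^-$ over the blocks, which is $e^{\kappa t_n+O(\eps n)}$. By \eqref{eq:itin}, $N^-(0,n)\ge e^{\kappa t_n-O(\eps n)}$. Now let $\eps\to0$.

(2) By (1) and \eqref{eq:width}, the set $H(I)$ is covered by $e^{\kappa t_n+o(n)}$ sets of diameter $e^{-2t_n/3+o(n)}$. This gives the upper bound.

For the lower bound, start from a $0$-tower $(j,0)$. At each successive cut, choose uniformly at random a tower crossing the previous one, and pick one of its floors inside the previous floor. The nested floors determine a random point $x\in\bar I$.

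Let $n$ be a large cut. Each itinerary up to time $n$ has probability at most $e^{-\kappa t_n+O(\eps n)}$. By \eqref{eq:itin}, so does each $n$-tower. By Lemma~\ref{lem:sep}, the $H$-preimage in $I$ of a ball of radius $2e^{-2t_n/3}$ meets only $e^{o(n)}$ $n$-towers. Hence $H(x)$ lies in any given ball of radius $e^{-2t_n/3}$ with probability at most $e^{-\kappa t_n+O(\eps n)}$.

Consecutive large cuts $n<n'$ satisfy $t_{n'}\le(1+O(\eps))t_n$. The mass distribution principle now gives $\dim_HH(I)\ge3\kappa/2-O(\eps)$.

(3) Let $J_n(x)$ be the number of $n$-floors in $I$ with the same itinerary as $x$. It is the product of the numbers $[c_m(x):c_{m'}(x)]$ over the blocks and gaps $[m,m']$.

Condition on the floor of $x$ at the start of a block. The logarithm of the factor for that block is within $\eps L$ of $\delta\bar tL$, except with probability $O(\eps)$, and it is always $O(L)$. By the strong law for bounded martingale differences, almost every $x$ satisfies
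\[ \log J_n(x)=\delta t_n+O(\eps n)\qquad\text{for large }n. \]

Clearly $J_n(x)\le\#c_n(x)$. By \eqref{eq:itin}, the set where $\#c_n(x)>n^2K_R^{2q+1}J_n(x)$ has measure at most $n^{-2}$. The Borel--Cantelli lemma gives the assertion about $\#c_n(x)$. The assertion about $\#^*c_n(x)$ then follows from \eqref{eq:balance} with $s=n^2D_n^4$.
\end{proof}

\subsection{Inequalities between the exponents}

\begin{prop}\label{prop:ineq}
We have $2/3<\kappa<1$ and $1-\kappa\le\delta<1$.
\end{prop}

\begin{proof}
Corollary~\ref{cor:thin} and Proposition~\ref{prop:exp}(3) give $\delta<1$. For $\eps>0$, the $n$-towers with $\#c\le e^{(1-\kappa-\eps)t_n}$ cover a subset of $I$ of length at most $e^{-\eps t_n+o(n)}$. This gives $\delta\ge1-\kappa$.

\emph{Proof that $\kappa<1$.} Let $C_1$ be such that $N(m,n)\le C_1e^{t_n-t_m}$ always. By Lemma~\ref{lem:pattern}(2), there is $k$ such that $N(0,k)\le C_1^{-1}e^{t_k-1}$ on a neighbourhood of $\omega_*$. A generic orbit visits this neighbourhood at a set of times of positive lower density. Using the corresponding blocks of length $k$, we get $N(0,n)\le C_1e^{t_n-q(n)}$. Hence $\kappa<1$.

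\emph{Proof that $\kappa>2/3$.} The interval $H_1(c)$ is covered by the intervals $H_1(c')$ of the $n$-towers $c'$ crossing $c$. So \eqref{eq:width} gives
\begin{equation}\label{eq:cover}
N^-(m,n)\ge(CR)^{-1}\,|\alpha_1|_m/|\alpha_1|_n\qquad\text{if $n$ is $R$-good.}
\end{equation}
We will improve the constant on a set of blocks of positive density.

First we claim that, for generic $\omega$ and every $0$-tower $c$,
\begin{equation}\label{eq:length}
\sum_{c'}|H_1(c')|\to\infty\qquad(n\to\infty),
\end{equation}
where $c'$ runs over the $n$-towers crossing $c$.

Fix an integer $s\ge1$, a type $j$, and a non-zero $u\in\Gamma\cap V_2$. Apply Lemma~\ref{lem:pattern} to $F=\{(j,u),(j,2u),\dots,(j,su)\}$, obtaining $k$ and a neighbourhood of $\omega_*$. By Lemma~\ref{lem:good}, there is $R'$ such that infinitely many visits $l$ to this neighbourhood are $R'$-good.

At such a time, each $l$-tower $c'$ crossing $c$ is itself crossed by $s$ distinct $(l+k)$-towers which are translates of one another by elements of $V_2$. Since $\psi_1$ vanishes on $V_2$, these $s$ towers have a common $H_1$-image. By \eqref{eq:width}, this interval occupies a proportion of $H_1(c')$ which is bounded below independently of $l$.

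By the Lebesgue density theorem, the union of these intervals has full measure in $H_1(c)$. Translating towers by the same elements of $V_2$, we see that each point of the union lies in $H_1(c')$ for at least $s$ $n$-towers $c'$ crossing $c$, once $n$ is large. By Fatou's lemma, the lower limit in \eqref{eq:length} is at least $s|H_1(c)|$. As $s$ is arbitrary, the claim follows.

Now $|H_1(c')|\le CA_{1,n}\le CD_n/|\gamma_1|_n$. Also $\|M_{1,n}\|/|\gamma_1|_n$ is bounded in $n$, because $\alpha_1,\gamma_1$ is a basis of $V_1$ and $|\alpha_1|_n\to0$. So \eqref{eq:length} implies that
\[ N^-(0,n)\,D_n/\|M_{1,n}\|\to\infty\qquad\text{for almost every }\omega . \]
Fix $R$ as in Lemma~\ref{lem:good} for $\eps=1/10$. By Fatou's lemma, there are arbitrarily large $L$ with $\PP(D_L\le R)>0.85$. Hence, for any $S$, there is $L$ such that
\[ \PP\big(N^-(0,L)\ge S\|M_{1,L}\|\big)>0.8 . \]

This is a condition on the pattern of length $L$. For generic $\omega$, let $\cB$ be the set of $m$ such that $\omega_m$ satisfies it and both $m$ and $m+L$ are $R$-good. This set has lower density at least $0.6$. On each of its blocks,
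\[ N^-(m,m+L)\ge S\,|\alpha_1|_m/|\alpha_1|_{m+L}. \]
Let $n$ be the end of the $q$-th block. Using \eqref{eq:cover} on the gaps and then \eqref{eq:itin}, we obtain
\[ N(0,n)\ge K_R^{-2q-1}\Big(\frac S{CR}\Big)^q\,\frac{|\alpha_1|_0}{|\alpha_1|_n}. \]
Take $S=2CRK_R^2$. Then $N(0,n)\ge2^qe^{2t_n/3+o(n)}$, and $q\ge n/(2L)$ for large $n$. Therefore $\kappa>2/3$.
\end{proof}

\subsection{Dimensions}
We use the standard identity $\dim_H(Z\times[0,1])=\dim_HZ+1$ to pass from subsets of $\hat I$ to unions of trajectories.

\begin{thm}\label{thm:dim}
Let $\omega$ be generic.
\begin{enumerate}
\item The union $\mathcal E$ of the escaping trajectories in $\hat X$ has dimension $1+\kappa$.
\item For almost every $x\in I$, the level $\cL(x)$ has dimension $1+\delta$, and the trajectory of $x$ visits $I$ a total of $T^{\delta+o(1)}$ times up to time $T$.
\item A regular vertical segment of length $T$ passes through $T^{\kappa+o(1)}$ distinct $0$-towers.
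\end{enumerate}
\end{thm}

\begin{proof}
(1) Every escaping trajectory has a last visit to some translate of $I$. A point of $I$ which never returns to $I$ lies in the highest floor in $I$ of its $n$-tower. So these points are covered by at most $|\cA|N(0,n)$ intervals of length at most $Ce^{-t_n}$. Hence $\dim_H(\mathcal E\cap\hat I)\le\kappa$.

Conversely, Theorem~\ref{thm:every} shows that $H(\mathcal E\cap\hat I)$ contains all but countably many points of $H(I)$. Since $H$ is locally H\"older of every exponent less than $2/3$, Proposition~\ref{prop:exp}(2) gives
\[ \dim_H(\mathcal E\cap\hat I)\ge\tfrac23\dim_HH(I)=\kappa . \]

(2) The level $\cL(x)$ meets at most $\#^*c_n(x)=e^{\delta t_n+o(n)}$ $n$-floors in $I$. So $\dim_H(\cL(x)\cap I)\le\delta$.

For the lower bound, let $\mu_z$ be the conditional probabilities of Lebesgue measure on $I$ with respect to $H$. Two floors in $I$ of the same tower are related by a translation preserving both Lebesgue measure and $H$. Thus, for almost every $z$, the measure $\mu_z$ gives them equal mass. The $n$-floor containing a point $y$ therefore has $\mu_z$-mass at most $1/\#c_n(y)$.

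By Proposition~\ref{prop:exp}(3), this bound is $e^{-\delta t_n+o(n)}$ for almost every $z$ and $\mu_z$-almost every $y$. Floors have length comparable to $e^{-t_n}$, and $t_{n+1}/t_n\to1$. So the mass distribution principle gives $\dim_H(\cL(x)\cap I)\ge\delta$. By minimality, every trajectory in $\cL(x)$ meets $I$, and hence $\dim_H\cL(x)=1+\delta$.

Next we count visits. Let $n$ be the first time at which all $n$-towers have height greater than $T$, so that $t_n\sim\log T$. Up to time $T$, the trajectory of $x$ makes at most two passages through $n$-towers. It therefore visits $I$ at most $2\#^*c_n(x)$ times.

Now let $n$ be the last time at which all $n$-towers have height at most $T$. The trajectory visits every floor of $c_n(x)$ lying above $x$. Given the tower, the floor of $x$ is uniformly distributed among its $\#c_n(x)$ floors in $I$. By the Borel--Cantelli lemma, for almost every $x$ and all large $n$, at least $n^{-2}\#c_n(x)-1$ of these floors lie above $x$. Both bounds are $T^{\delta+o(1)}$.

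(3) The $n$-tower $(j',v)$ crosses the $0$-tower $(j,u)$ if and only if $(j',v-u)$ crosses $(j,0)$. So every $n$-tower crosses at most $|\cA|N(0,n)$ distinct $0$-towers, and the towers of some type cross at least $N^-(0,n)$. By (P2) and Proposition~\ref{prop:exp}(1), every $n$-tower crosses $e^{\kappa t_n+o(n)}$ distinct $0$-towers.

A segment of length $T$ contains a complete passage through an $n$-tower and is contained in two passages through $n'$-towers, where $t_n\sim t_{n'}\sim\log T$. The assertion follows.
\end{proof}

\subsection{Application to the wind-tree model}

\begin{proof}[Proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}]
By Theorem~\ref{thm:CE}, for almost every $\theta$ the Teichm\"uller orbit of the rotated surface $X$ enters $\cS$ at a generic surface $\omega$. Passing to $\omega$ changes the metric by a bi-Lipschitz map and time by a constant factor. Neither change affects any of the statements.

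Levels of $H$ project homeomorphically onto levels of $\hat h$, which are closed in $X_\infty$. So closures, Radon measures and escaping trajectories correspond under the projection. Theorem~\ref{thm:A} is thus Theorem~\ref{thm:every}. Every regular trajectory meets a translate of $I$, so Theorem~\ref{thm:B} follows from Theorem~\ref{thm:typical}.

We turn to Theorem~\ref{thm:C}. The constants $\kappa$ and $\delta$ depend only on $\cN$, which is the same for all non-Veech tables. They satisfy the stated inequalities by Proposition~\ref{prop:ineq}.

Part (2) follows from Theorem~\ref{thm:dim}(1) and Proposition~\ref{prop:exp}(2), because $H(\hat X)$ is a countable union of translates of $H(I)$, together with countably many points.

Part (3) follows from Theorems~\ref{thm:typical} and \ref{thm:dim}(2). Indeed, on a minimal level, each non-empty relatively compact open set is covered by finitely many time shifts of any other. So the time spent in such a set is comparable to the number of visits to $I$, up to an additive constant.

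For part (1), note that the $0$-tower $(j,u)$ projects to the table within bounded distance of the point $\chi(u)$. If it meets a given level, then $\psi(u)$ lies in a fixed bounded set. By \eqref{eq:basis}, only boundedly many such $u$ share a value of $\chi$. Moreover, the time between collisions is bounded, because the vertical flow on $X$ is minimal. Hence the number of distinct obstacles hit by a long segment is comparable to the number of distinct $0$-towers it visits. The first assertion now follows from Theorem~\ref{thm:dim}(3).

For the second assertion, choose $n$ with $2t_n/3\sim\log r$. By Lemma~\ref{lem:sep}, the points of $\cL(p)$ which project within distance $r$ of $p$ lie in $e^{o(n)}$ $n$-towers. They therefore lie in at most $e^{\kappa t_n+o(n)}=r^{3\kappa/2+o(1)}$ $0$-towers.

Conversely, the trajectory of $p$ runs through the whole of $c_n(p)$, and so through $e^{\kappa t_n+o(n)}$ distinct $0$-towers. By \eqref{eq:tails}, they all project within distance $e^{2t_n/3+o(n)}$ of $p$. Taking $n$ maximal such that this distance is at most $r/2$ gives the matching lower bound.
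\end{proof}

\end{document}
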